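\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{summary}[theorem]{Summary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\T}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\sO}{\mathcal O}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mN}{\mathcal N}
\newcommand{\mT}{\mathcal T}
\newcommand{\mX}{\mathcal X}
\newcommand{\THH}{\mathrm{THH}}
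\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Et}{\mathrm{Et}}
\newcommand{\KU}{\mathrm{KU}_p}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\LK}{L_{K(1)}}

\title{Noncommutative de Rham comparison via Frobenius-untwists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach $p$-adic Galois representations to every smooth and proper dg category over a $p$-adic field, and prove that they are de Rham, with $D_{\mathrm{dR}}$ given by periodic cyclic homology. We assume neither an integral model nor an embedding into the derived category of a variety. The representations satisfy the K\"unneth formula, form local systems in families, and recover $K(1)$-local $K$-theory for geometric categories.
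\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thesubsection}{I.\arabic{subsection}}

This paper asks how much of \textit{$p$-adic Hodge theory} follows from \textit{cyclic homology over the sphere spectrum} alone, with no variety present.

Our answer is that Fontaine's de Rham comparison holds for all smooth and proper dg categories. Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field, $C$ its completed algebraic closure, and $G_K$ its absolute Galois group. The \textit{Hodge filtration} $\Fil^j\HP_i$ is the image of $\HC^-_{i+2j}\to\HP_{i+2j}\simeq\HP_i$.

\begin{maintheorem}
There is a symmetric monoidal functor $\mT\mapsto\Et(\mT_C)$ from smooth and proper $K$-linear categories to perfect modules over $p$-complete complex $K$-theory $\KU$. Its homotopy groups $\Et_i(\mT_C)$ are finitely generated $\Z_p$-modules with a continuous $G_K$-action, and the following hold.
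\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Theorem \ref{comparison})} There is a natural filtered $G_K$-equivariant isomorphism
$$
\Et_i(\mT_C)\otimes_{\Z_p}\BdR\,\simeq\,\HP_i(\mT/K)\otimes_K\BdR .
$$
\item \textup{(Theorem \ref{families})} In a smooth and proper family of categories over a $K$-variety $Y$, the groups $\Et_i$ are the stalks of a $\Z_p$-local system on $Y^{\mathrm{an}}$.
\item \textup{(Proposition \ref{Ktheory})} There is a natural multiplicative map $\LK K(\mT_C)\to\Et(\mT_C)$. It is an equivalence if $\mT_C$ is an admissible subcategory of $\Perf(X)$ for a smooth projective variety $X$.
\end{enumerate}
\end{maintheorem}

Below we give some context, outline the argument, and say what it leaves open.

\subsection{The story over the complex numbers}
Periodic cyclic homology is the de Rham cohomology of a category. In the smooth and proper case its Hodge-to-de Rham spectral sequence degenerates, by Kaledin \cite{Kal}. The missing part of a noncommutative Hodge structure \cite{KKP} is an integral lattice. Blanc \cite{Bla} constructed a candidate, but in general neither its finite generation nor its comparison with $\HP$ is known. The Main Theorem supplies both a lattice and a comparison in the $p$-adic setting.

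\subsection{The story with good reduction}
If $\mT$ has a smooth and proper model over $\sO_K$, then topological cyclic homology of the model is available. Building on \cite{BMS} and on the noncommutative crystalline cohomology of Petrov-Vologodsky \cite{PV}, Matsumoto \cite{Mat} extracted crystalline representations from it. He identified them with $K(1)$-local $K$-theory when $\mT_C$ is geometric.

Most categories over $K$ come with no such model, and nothing like semistable reduction or alterations is known for them. Nor can $\TC$ be applied to $\mT$ itself, since its $p$-completion vanishes on $\Q$-linear categories.

\subsection{A sketch of the proof of the Main Theorem}
We start from the Frobenius-untwists $\TP^{(-1)}$ and $\TC^{-(-1)}$, which Gregoric \cite{Gre}, following Manam \cite{Man}, uses to enhance the prismatization stacks. They make sense for categories, and unlike $\TP$ they satisfy the K\"unneth formula for \textit{all} categories. This lets us combine them with Efimov's theorem \cite{Efi} that localizing motives form a rigid category. His theorem writes the motive of $\mT$ canonically as a filtered colimit of motives $M_i$ over $\sO_K$ along trace-class maps. The $M_i$ replace the missing model, and
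$$
\Et(\mT_C)\,=\,\LK\varinjlim_i\TC(M_i\otimes_{\sO_K}\sO_C).
$$

The untwists of the $M_i$ form an ind-object over $A_{\mathrm{inf}}$. Categories supported on the special fiber are invisible near the divisor $p=0$, and near each of the Frobenius translates $\varphi^k(\xi)=0$, $k\ge1$, of the de Rham point. We deduce that our ind-object is perfect near all these divisors. Near $p=0$ it computes $\Et$. Frobenius identifies the germs at the translates with one another, and relates them to cyclic homology. The translates accumulate at $p=0$, and this produces the period isomorphism.

\subsection{Consequences of the Main Theorem}
Passing to graded pieces gives a Hodge-Tate decomposition
$$
\Et_i(\mT_C)\otimes_{\Z_p}C\,\simeq\,\bigoplus_{j\in\Z}\HH_{i+2j}(\mT/K)\otimes_KC(-j).
$$
By the $p$-adic monodromy theorem \cite{Ber}, the representations $\Et_i(\mT_C)[1/p]$ are potentially semistable. Thus after a finite extension of $K$, the periodic cyclic homology of any smooth and proper category underlies an admissible filtered $(\varphi,N)$-module.

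Two further consequences do not mention $\Et$. Rational $K(1)$-local $K$-theory of $\mT_C$ modulo numerical equivalence is a de Rham representation (Corollary \ref{numerical}). Over any field of characteristic zero, an endofunctor of a smooth and proper category acts on $\HP_i$ with an integral characteristic polynomial (Corollary \ref{integrality}), as Blanc's lattice conjecture predicts.

\subsection{What remains open}
We do not prove that $\LK K(\mT_C)\to\Et(\mT_C)$ is always an equivalence. By Proposition \ref{Ktheory}, that is equivalent to the K\"unneth formula for $K(1)$-local algebraic $K$-theory. In particular, the conjectures of \cite{Bla} and \cite{Mat}, which concern algebraic $K$-theory itself, are not settled here.

\subsection{Relationship to other work}
Refining a localizing invariant by means of rigidity, and using this to reach the generic fiber, are ideas of Efimov and Scholze; see \cite{Efi}, \cite{MW}. In lectures, Scholze has sketched a description of refined $\TC^-$ of $C$ by overconvergent functions, with a view towards $A_{\mathrm{inf}}$-cohomology of generic fibers. That picture is the origin of Section \ref{generic}, and the trace-class argument in Proposition \ref{torsion} follows Meyer-Wagner \cite{MW}. We know of no written comparison theorem based on it, and we use no announced result. Decompletions of $\TC^-$ beyond qrsp rings are also studied by Mao \cite{Mao}. Our period map imitates Berger's localization maps $\iota_n$ from \cite{Ber}. The use of $K$-theory in comparison theorems goes back to Nizio\l{} \cite{Niz}.

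\section{Frobenius-untwists for categories}\label{untwists}

A \textit{category} over a ring is a small idempotent-complete stable $\infty$-category, linear over that ring. It is smooth and proper if and only if it is dualizable, and then its dual is $\mT^{\op}$. We write $X/f$ for a cofiber and $\T$ for the circle. All variants of $\THH$ are $p$-completed unless stated otherwise.

We need two kinds of base rings: noetherian ones to prove finiteness, and perfectoid ones to see the Galois action.

\begin{cons}
A \textit{perfectoid frame} is a $p$-torsion-free perfectoid $\sO_C$-algebra $S$. For $S$-linear categories, $\THH$ has its usual meaning.

A \textit{regular frame} is a $p$-completely \'etale algebra $S$ over
$$
\sO_L\langle x_1,\dots,x_d\rangle/(x_1\cdots x_r-\pi_L),\qquad 1\le r\le d,
$$
where $L/K$ is finite with uniformizer $\pi_L$. Here $\THH$ means $\THH(-/\mathbf S[x_1,\dots,x_d])$, with the cyclotomic structure of \cite[Section 11.1]{BMS}. The case $S=\sO_L$, $d=r=1$, is the \textit{Breuil-Kisin frame}.

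A map $S\to S'$ from a regular frame to a perfectoid frame is a ring map together with compatible $p$-power roots in $S'$ of the $x_i$. It induces cyclotomic maps $\THH(\mC)\to\THH(\mC_{S'})$, because $\THH$ relative to $\mathbf S[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$ agrees $p$-adically with absolute $\THH$.
\end{cons}

For a frame $S$, set
$$
\bH=\THH(S),\qquad\bN=\TC^-(S),\qquad\bP=\TP(S),\qquad A=\pi_0(\bN).
$$
There are the usual maps $\can,\varphi:\bN\to\bP$.

\begin{lemma}\label{coefficients}
Let $S$ be a frame.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The ring $A$ is complete for a regular sequence $(p,\xi)$ with $A/\xi=S$, and
$$
\pi_*\bN=A[u,t]/(ut-\xi),\qquad\bH=\bN/t,\qquad\can:\bN[1/t]\simeq\bP,
$$
with $u$ in degree $2$ and $t$ in degree $-2$. If $S$ is regular, then $A$ is regular noetherian of finite dimension. If $S$ is perfectoid, then $A=A_{\mathrm{inf}}(S)$ and $\varphi:\bN[1/u]\simeq\bP$.
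\item The element $\varphi(u)$ is a unit. With $\xi_k:=\varphi^k(\xi)$, we have $\bH^{tC_p}=\bP/\xi_1$. For $k\ge1$, the difference $\xi_k-\xi^{p^k}$ is $p$ times a unit.
\item For every $\bN$-module $X$ we have $\LK X\simeq X[1/\xi]^\wedge_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For perfectoid and Breuil-Kisin frames, (i) and (ii) follow from \cite[Propositions 6.2, 6.3 and 11.10]{BMS} and the fact that $\xi$ is distinguished. For a regular frame, the $p$-completion of $S[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$ is perfectoid. As in \textit{loc.\ cit.}, faithfully flat base change to it shows that $\pi_*\bH=S[u]$, with $u$ coming from the Breuil-Kisin frame. The homotopy fixed point spectral sequence degenerates, and the remaining claims are inherited from that frame.

For (iii), we must show that $(p,v_1)$ and $(p,\xi)$ have the same radical in $\pi_*\bN$. Every frame receives a map from a Breuil-Kisin frame, so by faithful flatness we may take $S=\sO_C$. Then $K(\sO_C)^\wedge_p\simeq\TC(\sO_C)\simeq\mathrm{ku}^\wedge_p$, see \cite{HN}, and $v_1=\beta^{p-1}$ up to a unit modulo $p$. Write $\beta=bu$ with $b\in A$. Since $\beta$ generates the kernel of $\varphi-\can$ on $\pi_2$, the element $b$ is not divisible by $p$. It is not a unit, since $\varphi(b)$ is a multiple of $b\xi$. So $b$ and $\xi$ are both pseudo-uniformizers of $A/p=\sO_C^\flat$, and $\beta t=b\xi$ gives the claim.
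\end{proof}

Let $\mD$ and $\mD_{\bP}$ be the $\infty$-categories of $(p,\xi)$-complete modules over $\bN$ and $\bP$, with the completed tensor product $\otimes$. Completed base change gives symmetric monoidal functors $\can^*,\varphi^*:\mD\to\mD_{\bP}$.

The next lemma is standard. We record it because our spectra will not be bounded below.

\begin{lemma}\label{Tate}
Let $X$ be an $\bH$-module in spectra with $\T$-action. Then $X^{h\T}$ is $t$-complete and $X^{h\T}/t\simeq X$. If $X$ is $p$-complete, then the $p$-completion of $(X^{tC_p})^{h\T/C_p}$ is $\can^*(X^{h\T})$.
\end{lemma}

\begin{proof}
Since $\bN$ is complex orientable, representation spheres have Thom isomorphisms over $\bH$. Up to units, the Euler class of the standard character is $t$, which gives the first two claims and $X^{t\T}=X^{h\T}[1/t]$. The Euler class of its $p$-th power is $\xi_1t$, so $X^{tC_p}=X^{t\T}/\xi_1$. The first two claims, applied to $\T/C_p$, identify $(X^{tC_p})^{h\T/C_p}$ with the $\xi_1$-completion of $X^{t\T}$.
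\end{proof}

\begin{cons}\label{decompletion}
Let $\mC$ be an $S$-linear category, and put $\TP(\mC):=\can^*\TC^-(\mC)$. By Lemma \ref{Tate}, the cyclotomic Frobenius gives a $\bP$-linear map
$$
\TP^{(-1)}(\mC):=\varphi^*\TC^-(\mC)\longrightarrow\TP(\mC).
$$
Viewing both sides as $\bN$-modules through $\can$, we set
$$
\mN(\mC)\,:=\,\TC^-(\mC)\times_{\TP(\mC)}\TP^{(-1)}(\mC)\,\in\,\mD .
$$
This is the pullback which defines $\TC^{-(-1)}$ of a qrsp ring in \cite[Section 1]{Gre}.
\end{cons}

\begin{prop}\label{Kunneth}
The functor $\mN$ is a symmetric monoidal localizing invariant which preserves filtered colimits. It commutes with base change along maps of frames. There are symmetric monoidal equivalences
$$
\mN/t\simeq\THH,\qquad\varphi^*\mN\simeq\TP^{(-1)}\simeq\can^*\mN .
$$
If $S$ is perfectoid, the equalizer of the resulting maps $\varphi,\can:\mN\rightrightarrows\can^*\mN$ is $\TC$.
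\end{prop}

\begin{proof}
All functors and maps in Construction \ref{decompletion} are lax symmetric monoidal. The element $t$ is invertible on the fiber of $\mN\to\TC^-$. Hence $\mN/t\simeq\THH$. The functor $\varphi^*$ also kills this fiber, since $\varphi(t)$ is divisible by $\xi_1$. Applying $\can^*$ to the pullback square gives $\can^*\mN\simeq\TP^{(-1)}$.

The functors $X\mapsto X/t$ and $X\mapsto(\can^*X)/\xi_1$ are the completed base changes from $\bN$ to $\bH$ and to $\bH^{tC_p}$. They are symmetric monoidal, preserve colimits, and are jointly conservative on $\mD$. They carry $\mN(\mC)$ to $\THH(\mC)$ and to the $p$-completion of $\THH(\mC)\otimes_{\bH,\varphi}\bH^{tC_p}$. These two functors of $\mC$ have all the asserted properties, so $\mN$ does too.

Finally, a point of the equalizer consists of $x\in\TC^-$, $y\in\TP^{(-1)}$, an identification of $y$ with the image of $x$, and an identification of $\can(x)$ with the image of $y$. Cancelling $y$ leaves the equalizer of $\TC^-\rightrightarrows\TP$.
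\end{proof}

\begin{lemma}\label{torsion rings}
In the ring $\pi_0\mN(S/p^n)$, some power of $\xi$ is divisible by $p$, and $p^n$ is divisible by $\xi_k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
The ring $Q=\mN(S/p^n)$ is an algebra over $K(\Z/p^n)$, which is $K(1)$-acyclic by Bhatt-Clausen-Mathew \cite{BCM}. The first claim follows from Lemma \ref{coefficients}(iii).

Since $Q/t$ is connective, $Q[1/t]$ is already complete, and $\pi_0Q=\pi_0\can^*Q$. So this ring has a $\varphi$-semilinear endomorphism. The quotient $(\can^*Q)/\xi_1$ is an algebra over $\THH(S/p^n)$, whence $p^n\in(\xi_1)$. Now apply the endomorphism repeatedly.
\end{proof}

\section{Passing to the generic fiber}\label{generic}

Let $\mathcal U:\mathrm{Cat}^{\mathrm{perf}}_\Lambda\to\Mot_\Lambda$ be the universal filtered-colimit-preserving localizing invariant over a commutative ring $\Lambda$. It is symmetric monoidal, and the unit corepresents $K$-theory. By Proposition \ref{Kunneth}, the functor $\mN$ and its Frobenius factor through $\Mot_S$.

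A map $X\to Y$ in a symmetric monoidal $\infty$-category is \textit{trace-class} if it is the composite $X\to X\otimes X'\otimes Y\to Y$ for some maps $\mathbf 1\to X'\otimes Y$ and $X\otimes X'\to\mathbf 1$. Symmetric monoidal functors preserve such maps. A trace-class map of modules over an $\mathbb E_\infty$-ring factors through a perfect module. We form Ind-categories of large categories by restricting to $\kappa$-compact objects for a sufficiently large $\kappa$.

\begin{summary}\label{rigidity}
The main theorem of \cite{Efi} says that $\Mot_\Lambda$ is rigid. We use the following standard consequences of rigidity, see \cite{Efi}, \cite{MW}, \cite{Ram}.
\begin{enumerate}[label=(\roman*)]
\item The colimit functor $\Ind(\Mot_\Lambda)\to\Mot_\Lambda$ has a fully faithful left adjoint $\widehat y$. It is symmetric monoidal and commutes with base change in $\Lambda$.
\item A map $M'\to M$ is trace-class if and only if it lifts to a map $M'\to\widehat y(M)$.
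\item If $\widehat y(M)=\{M_i\}$, then for each $i$ some transition map $M_i\to M_j$ is trace-class.
\end{enumerate}
\end{summary}

\begin{cons}\label{realization}
For a category $\mC$ over a frame $S$, write $\widehat y(\mathcal U(\mC))=\{M_i\}$ and set
$$
\mX(\mC):=\{\mN(M_i)\}\in\Ind(\mD).
$$
This is a symmetric monoidal localizing invariant which preserves filtered colimits, and $\varphi^*\mX\simeq\can^*\mX$. Let $\Gamma$ be the functor on $\Ind(\mD)$ or $\Ind(\mD_\bP)$ corepresented by the unit. It takes the \textit{uncompleted} colimit. For perfectoid $S$, the \textit{\'etale realization} is
$$
\Et(\mC):=\LK\,\mathrm{eq}\big(\Gamma\mX(\mC)\rightrightarrows\Gamma\can^*\mX(\mC)\big)=\LK\varinjlim_i\TC(M_i).
$$
It is lax symmetric monoidal, and functorial in the ring $S$ without reference to its $\sO_C$-algebra structure. Since $K(\mC)=\varinjlim K(M_i)$, there is a lax symmetric monoidal transformation $\LK K\to\Et$.
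\end{cons}

We apply this to $S[1/p]$-linear categories, regarded as $S$-linear. The unit $\mX(S[1/p])$ is complicated, so we restrict to some loci on which it becomes simple.

\begin{cons}
Let $(f,g)$ be a regular sequence in $A$ with the same radical as $(p,\xi)$. Let $\bN\langle z\rangle\in\mD$ be the completed monoid algebra on one generator. Define objects of $\Ind(\mD)$ by
$$
R^m=\bN\langle z\rangle/(g^mz-f),\qquad\bU^m(f,g)=R^m[1/g].
$$
Informally, $\bU^m(f,g)$ is the ring of functions on the locus $|f|\le|g|^m\ne0$.
\end{cons}

\begin{lemma}\label{germs}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f$ acts on $Y\in\mD$ as $g^mw$ for some endomorphism $w$, then $Y[1/g]\simeq Y\otimes\bU^m(f,g)$.
\item The object $\bU^m(f,g)$ is an idempotent commutative algebra, and $\bU^{m+1}(f,g)$ is an algebra over it. The map $\bN[1/g]\to\bU^m(f,g)$ is an equivalence modulo $f$.
\item If $Q$ is a commutative algebra in $\mD$ with $g^a\in f\pi_0Q$, then $Q\otimes\bU^m(f,g)=0$ for $m>a$.
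\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $Y\otimes R^m$ is the cofiber of $(z-w)g^m$ on $Y\langle z\rangle$, and the cofiber of $z-w$ is $Y$.

A non-zero-divisor in an even $\mathbb E_\infty$-ring acts nullhomotopically on its own cofiber, as the obstruction lies in odd degree. So (i) applies to $R^m$, to $R^{m+1}$ and to $\bN/f$. This proves (ii), because idempotent objects have unique commutative algebra structures \cite[Section 4.8.2]{HA}.

In (iii), write $g^a=fh$. Then $h(g^mz-f)=-g^a(1-hg^{m-a}z)$, and the last factor is a unit in $\pi_0Q\langle z\rangle$.
\end{proof}

Put $\bU(f,g)=\varinjlim_m\bU^m(f,g)$. The cases we need are
$$
\bU_k:=\bU(\xi_k,p)\quad(0\le k<\infty),\qquad\bU_\infty:=\bU(p,\xi).
$$
Lemma \ref{germs}(i) and Lemma \ref{coefficients}(ii) give the following three facts.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} $\varphi^*\bU_k\simeq\can^*\bU_{k+1}$, where $\infty+1=\infty$. This is clear for finite $k$. For $k=\infty$, note that $\xi_1$ and $\xi^p$ differ by a unit on $R^m$ for $m>p$, for both of the pairs $(p,\xi)$ and $(p,\xi_1)$.
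\item\label{U2} If $1\le k<\infty$ and $m\le p^k$, then $\bU_k$ is an algebra over $\bU^m_\infty$. Indeed, for the pair $(\xi_k,p)$, the elements $p$ and $\xi^{p^k}$ differ by a unit on $R^{m'}$ when $m'\ge2$.
\item\label{U3} In particular $\xi=ut$ is invertible on $\bU_k$ for $1\le k\le\infty$.
\end{enumerate}

\begin{prop}\label{torsion}
Let $1\le k\le\infty$. For every $S$-linear category $\mC$, the map
$$
\mX(\mC)\otimes\bU_k\to\mX(\mC[1/p])\otimes\bU_k
$$
is an equivalence. Consequently $\mT\mapsto\mX(\mT)\otimes\bU_k$ is a symmetric monoidal functor from $S[1/p]$-linear categories to $\bU_k$-modules.
\end{prop}

\begin{proof}
We first show that $\Perf(\Z/p^{2n})\to\Perf(\Z/p^n)$ is trace-class over $\Z$. The category $\Perf(\Z/p^{2n})$ pairs with $D^b(\Z/p^{2n})$ into $\Perf(\Z)$. So it suffices to show that the bimodule $\Z/p^n$ lies in $D^b(\Z/p^{2n})\otimes\Perf(\Z/p^n)$. This holds because it is a summand of $\Z/p^n\otimes^L_{\Z}\Z/p^n$. Indeed, let the Koszul algebra $\Z[y]/y^2$, $dy=p^{2n}$, act on $\Z[x]/x^2$, $dx=p^n$, by $y\mapsto p^nx$. Both the differential and the action of $y$ vanish modulo $p^n$.

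By Summary \ref{rigidity}(ii), the unit of the algebra $\mX(S/p^n)$ therefore factors through $\mN(S/p^{2n})$. The latter is killed by $\bU_k$, by Lemmas \ref{torsion rings} and \ref{germs}(iii). So $\mX(S/p^n)\otimes\bU_k=0$, and $\mX(-)\otimes\bU_k$ vanishes on all $S/p^n$-linear categories. The kernel of $\mC\to\mC[1/p]$ is the filtered colimit of the categories $\mC\otimes_{\Z}D^b(\Z/p^n)$, which proves the first claim. The second follows since tensor products of $S[1/p]$-linear categories may be computed over $S$.
\end{proof}

Call a module over an algebra in $\Ind(\mD)$ \textit{perfect} if it lies in the thick subcategory generated by the unit. The next result is where we need regular frames.

\begin{prop}\label{Fredholm}
If $S$ is a regular frame, then every dualizable $\bU(f,g)$-module is perfect.
\end{prop}

\begin{proof}
The unit of $\Ind(\mD)$ is compact, so dualizable modules are compact. Compact modules and duality data descend along filtered colimits of algebras. It thus suffices to treat a dualizable module $V$ over $\bU^m=\bU^m(f,g)$.

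The graded rings $\pi_*\bN$ and $\pi_*\bN\langle z\rangle$ are noetherian, regular and finite-dimensional, as one sees modulo $t$ and after inverting $t$. Put $B=\pi_*R^m$. Then $B[1/g]$ is also regular, since $\partial_z(g^mz-f)=g^m$.

\textit{Step 1: $\pi_*\Gamma V$ is finitely generated over $B[1/g]$.} By compactness, $V$ is a retract of $Y[1/g]$, where $Y=X\otimes R^m$ and $X\in\mD$. Let $e$ be the corresponding idempotent. Likewise the dual of $V$ is a retract of some $Y'[1/g]$. Put $Z=R^m\otimes Y'$. Clearing denominators in the coevaluation and the evaluation gives maps
$$
c:\bN\to X\otimes Z,\qquad\varepsilon:Z\otimes Y\to R^m
$$
in $\mD$, for which
$$
e_0:Y\xrightarrow{c\otimes1}X\otimes Z\otimes Y\xrightarrow{1\otimes\varepsilon}X\otimes R^m=Y
$$
becomes $g^ae$ after inverting $g$. Multiplying $c$ by a power of $g$, we may assume that $e_0^2=g^ae_0$. We may also assume that $e_0$ commutes with $z$, because $g^mz=f$ on $Y$. Then $M=e_0\pi_*Y$ is a graded $B$-module, derived $g$-complete in each degree, with $M[1/g]=\pi_*\Gamma V$.

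Modulo $g^{a+1}$, the tensor product $X\otimes Z$ needs no completion. As an $\bN$-module, $X$ is a filtered colimit of perfect modules. So $c$ modulo $g^{a+1}$ comes from $P\otimes Z/g^{a+1}$ for some perfect $\bN$-module $P\to X$. Therefore the composite of $e_0$ with $Y\to Y/g^{a+1}$ factors through
$$
P\otimes R^m/g^{a+1}\to X\otimes R^m/g^{a+1}.
$$
This map is $B$-linear on homotopy groups, and those of its source are finitely generated. Since $B$ is noetherian, $M\subseteq F+g^{a+1}\pi_*Y$ for a finitely generated submodule $F\subseteq M$. Applying $e_0$ gives
$$
g^aM=g^aF+g^{a+1}M .
$$
By the derived Nakayama lemma, $g^aM=g^aF$ is finitely generated.

\textit{Step 2: if $\Gamma V=0$, then $V=0$.} In this case $g^aM$ is finitely generated and $g$-power torsion, so some $g^be_0$ vanishes on homotopy groups. The ring $\pi_*\bN$ has finite global dimension, say $n$. By the universal coefficient spectral sequence, any composite of $n+1$ maps of $\bN$-modules which vanish on homotopy groups is null. So the idempotent $e$ is nilpotent, hence zero.

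\textit{Step 3.} By Step 1 and regularity, $\pi_*\Gamma V$ has a finite resolution by finitely generated projective modules. So $\Gamma V$ is a perfect $\Gamma\bU^m$-module. The cofiber of $\bU^m\otimes_{\Gamma\bU^m}\Gamma V\to V$ is dualizable and is killed by $\Gamma$. It vanishes by Step 2.
\end{proof}

For a perfectoid frame, let $\bE=\LK\bN\simeq\LK\bP$, the identification being through $\can$. It has a Frobenius automorphism, and $\pi_*\bE=W(S[1/p]^\flat)[\beta^{\pm1}]$. A \textit{Frobenius module} is a perfect $\bE$-module $V$ with a semilinear automorphism $\Phi$. We write $V^\Phi$ for the fiber of $\Phi-1$.

\begin{theorem}\label{perfectness}
Let $S_0\to S$ be a map from a regular frame to a perfectoid frame. For a smooth and proper category $\mT$ over $S_0[1/p]$, write $\mX=\mX(\mT_S)$ and
$$
V_k(\mT)=\Gamma(\mX\otimes\bU_k),\qquad1\le k\le\infty .
$$
\begin{enumerate}[label=\textup{(\roman*)}]
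\item The functor $V_k$ is symmetric monoidal, with values in perfect $\Gamma\bU_k$-modules. It commutes with base change in $S$.
\item Both arrows in
$$
V_k\longrightarrow\Gamma\varphi^*(\mX\otimes\bU_k)\simeq\Gamma\can^*(\mX\otimes\bU_{k+1})\longleftarrow V_{k+1}
$$
are equivalences. They define a semilinear equivalence $\Phi:V_k\simeq V_{k+1}$.
\item The $p$-completion $V$ of $V_\infty(\mT)$ is a Frobenius module, and $\Et(\mT_S)\simeq V^\Phi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Over $S_0$, the module $\mX(\mT)\otimes\bU_k$ is dualizable by Proposition \ref{torsion}, and so perfect by Proposition \ref{Fredholm}. Both $\mX$ and $\bU_k$ commute with base change, so it is also perfect over $S$. On perfect modules, $\Gamma$ is symmetric monoidal and commutes with base change. This gives (i).

The middle equivalence in (ii) comes from \ref{U1}. By perfectness, it suffices to check the two arrows on the unit. There they are the localizations of $\Gamma\bU_k$ at $u$ and of $\Gamma\bU_{k+1}$ at $t$, so \ref{U3} applies.

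By Lemma \ref{germs}(ii), $V=(\Gamma\mX)[1/\xi]^\wedge_p$, which is $\LK\Gamma\mX$. The same holds for $\can^*\mX$. So (iii) follows from (ii) and the definition of $\Et$.
\end{proof}

\begin{remark}
The regular frame is used only to prove perfectness. The objects $V_k$ and the maps $\Phi$ depend only on $\mT_S$. They are functorial in $S$, since $\bU^m(f,g)$ depends only on the ideals $(f)$ and $(g)$.
\end{remark}

\section{The comparison theorem}

\begin{lemma}\label{Lang}
Let $S$ be a perfectoid frame for which $S[1/p]$ is an algebraically closed field. For every Frobenius module $V$, the $\KU$-module $V^\Phi$ is perfect, and $V^\Phi\otimes_{\KU}\bE\simeq V$.
\end{lemma}

\begin{proof}
Each $\pi_iV$ is finitely generated over the Witt ring $W$ of an algebraically closed field. By Lang's theorem, $\Phi-1$ is surjective on it, and $(\pi_iV)^{\Phi=1}\otimes_{\Z_p}W=\pi_iV$.
\end{proof}

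For the rest of this section, $S_0=\sO_K$, $S=\sO_C$, and $\mT$ is smooth and proper over $K$.

\begin{prop}\label{etale end}
The functor $\mT\mapsto\Et(\mT_C)$ is symmetric monoidal, with values in perfect $\KU$-modules. Moreover
$$
\Et_i(\mT_C)[1/p]\,=\,\big(\pi_iV_\infty(\mT)[1/p]\big)^{\Phi=1}.
$$
\end{prop}

\begin{proof}
The first claim follows from Theorem \ref{perfectness} and Lemma \ref{Lang}, since $\bE$ is faithfully flat over $\KU$.

The ring $\pi_0\Gamma\bU_\infty=\varinjlim A_{\mathrm{inf}}\langle p/\xi^m\rangle[1/\xi]$ is the integral Robba ring $\widetilde{\mathcal R}^{\mathrm{int}}$. It is a discrete valuation ring with completion $W(C^\flat)$. Every finite free module over it with a bijective semilinear Frobenius has a basis of fixed vectors \cite[Theorem 8.5.3]{KL}, \cite[Theorem 12.3.4]{SW}. Applying this to $\pi_iV_\infty$ modulo torsion shows that $\pi_iV_\infty[1/p]$ and $\pi_iV[1/p]$ have the same fixed vectors.
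\end{proof}

We turn to the de Rham side. The $p$-completed cotangent complex of $\sO_K$ over $\Z$ is bounded torsion, so absolute $\THH$ satisfies $\THH(\sO_K)[1/p]\simeq K$. Hence $\bH[1/p]$ is a $K$-algebra, equivariantly for $\T\times G_K$. Put
$$
\bB=(\bH[1/p])^{h\T}[1/u],\qquad D(\mT)=\HC^-(\mT/K)\otimes_{K^{h\T}}\bB .
$$
The functor $D$ is symmetric monoidal, because $\HH(\mT/K)$ with its circle action is a finite extension of shifts of $K$.

The generator $\tau\in\pi_{-2}(K^{h\T})$ maps to a $G_K$-invariant unit multiple of $t$. Since $ut=\xi$, we get
\begin{equation}\label{periods}
\pi_{2j}\bB\,=\,\BdR^+\cdot u^j\,=\,\Fil^j\BdR\cdot\tau^{-j}.
\end{equation}
The induced map $K\to\BdR^+$ is $G_K$-invariant and lifts $K\to C$, so it is the usual one.

\begin{prop}\label{de Rham end}
There is a natural multiplicative $G_K$-equivariant map $\iota_1:V_1(\mT)\to D(\mT)$.
\end{prop}

\begin{proof}
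As in Theorem \ref{perfectness}(ii), we have
$$
V_1\simeq\Gamma\can^*(\mX\otimes\bU_1)\simeq\Gamma\varphi^*(\mX\otimes\bU_0).
$$
Regard the right side as an $\bN$-module through $\varphi$, so that $\varphi^*$ is the completed localization at $u$. We will identify its $t$-completion with $D(\mT)$. Since $u$ is invertible, this is the same as its $\xi$-completion.

Let $\{M_i\}=\widehat y(\mathcal U(\mT))$, formed over $\sO_K$. For $M\in\Mot_{\sO_K}$, put
$$
h(M)=\THH(M)\otimes_{\THH(\sO_K)}\bH,
$$
where for the moment $\THH$ is absolute and nothing is completed except $\bH$. The functor $h$ is symmetric monoidal and preserves colimits, and $\mX/t=\{h(M_i)^\wedge_p\}$. By Summary \ref{rigidity}(iii), the transition maps of $\{h(M_i)\}$ cofinally factor through perfect $\bH$-modules. Such modules are $p$-complete, and remain so after inverting $u$. So the completions do not affect the colimits:
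$$
\Gamma\mX/t\simeq h(\mT),\qquad(\Gamma\varphi^*\mX)/t\simeq h(\mT)[1/u].
$$
Note that $h(\mT)=\HH(\mT/K)\otimes_K\bH[1/p]$, on which $p$ is invertible. With Lemma \ref{germs}(ii), it follows that the maps
$$
(\Gamma\mX)[1/u]\to\Gamma\varphi^*\mX\to\Gamma\varphi^*(\mX\otimes\bU_0)
$$
are equivalences modulo $t$. By Lemma \ref{Tate}, so is the map
$$
\Gamma\mX\to\big(\varinjlim h(M_i)^\wedge_p\big)^{h\T}\simeq h(\mT)^{h\T}\simeq\HC^-(\mT/K)\otimes_{K^{h\T}}(\bH[1/p])^{h\T}.
$$
Inverting $u$ on the right gives $D(\mT)$. It is $t$-complete, being perfect over $\bB$.
\end{proof}

\begin{cons}[The period map]\label{period map}
For $1\le k<\infty$, let $\iota_k=\iota_1\circ\Phi^{1-k}:V_k\to D$. Take a class $x\in\Et_i(\mT_C)[1/p]$, and view it as a $\Phi$-fixed element of $\pi_iV_\infty[1/p]$ by Proposition \ref{etale end}. It is defined over $\bU^m_\infty$ for some $m$. By \ref{U2}, it restricts to classes $x_k\in\pi_iV_k$ for all large $k$. Two choices of representative give the same $x_k$ for large $k$.

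The equation $\Phi x=x$ says that the images of $x$ under $\varphi$ and $\can$ agree in $\pi_i\Gamma\can^*(\mX\otimes\bU_\infty)[1/p]$. They therefore agree over some $\bU^{m'}_\infty$. Maps out of idempotent algebras are unique, so restriction gives $\Phi x_k=x_{k+1}$ for large $k$. Thus
$$
\rho(x):=\iota_k(x_k)\in\pi_iD(\mT)
$$
is independent of $k\gg0$. The map $\rho$ is $\Q_p$-linear, natural in $\mT$, $G_K$-equivariant, unital, and compatible with external products, because every map used to define it is.
\end{cons}

\begin{theorem}\label{comparison}
For every smooth and proper category $\mT$ over $K$, the period map induces a $G_K$-equivariant isomorphism
$$
\Et_i(\mT_C)\otimes_{\Z_p}\BdR^+\,\simeq\,\Fil^0\big(\HP_i(\mT/K)\otimes_K\BdR\big).
$$
In particular, $\Et_i(\mT_C)[1/p]$ is a de Rham representation, and its $D_{\mathrm{dR}}$ is $\HP_i(\mT/K)$ with the Hodge filtration.
\end{theorem}

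\begin{proof}
By Proposition \ref{etale end}, $\mT\mapsto\Et_*(\mT_C)[1/p]$ is symmetric monoidal, with values in finite graded modules over the graded field $\Q_p[\beta^{\pm1}]$. Choose a homogeneous basis $(x_a)$ for $\mT$, and the dual basis $(y_a)$ for $\mT^{\op}$. The coevaluation functor of $\mT$ sends $1$ to $\sum_ax_a\otimes y_a$. The evaluation functor sends $y_a\otimes x_b$ to $\delta_{ab}$.

The same two identities hold for the classes $\rho(x_a)$ and $\rho(y_a)$. Since $D$ is symmetric monoidal, they say that the maps
$$
\bigoplus_a\Sigma^{|x_a|}\bB\,\rightleftarrows\,D(\mT),
$$
given by the $\rho(x_a)$ and by pairing with the $\rho(y_a)$, are mutually inverse. The class $\rho(\beta)$ is a unit of degree $2$, so $\pi_*\bB=\BdR^+[\rho(\beta)^{\pm1}]$. Hence
$$
\Et_i(\mT_C)\otimes_{\Z_p}\BdR^+\simeq\pi_iD(\mT).
$$

The ring $\pi_*\bB$ is flat over $K[\tau]$, so $\pi_*D(\mT)=\HC^-_*(\mT/K)\otimes_{K[\tau]}\pi_*\bB$. We have just seen that this is free. Since $\tau$ is not a unit in $\pi_*\bB$, the module $\HC^-_*$ has no $\tau$-torsion. (This reproves Kaledin's degeneration theorem over $K$.) By \eqref{periods},
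$$
\pi_iD(\mT)=\sum_j\Fil^j\HP_i(\mT/K)\otimes_K\Fil^{-j}\BdR,
$$
as claimed. Continuity of the Galois action is the case $Y=\mathrm{Spec}(K)$ of Theorem \ref{families}, whose proof does not use the period map.
\end{proof}

\begin{remark}
Suppose that $\mT=\mC[1/p]$ with $\mC$ smooth and proper over $\sO_K$. The motive of $\mC$ is dualizable, so $\mX(\mC_{\sO_C})=\mN(\mC_{\sO_C})$. Proposition \ref{torsion} then gives $\Et(\mT_C)\simeq\LK\TC(\mC_{\sO_C})$. In particular, the right side is independent of the model.
\end{remark}

\section{Recovering structure on the \'etale realization}

We now prove the analogue of smooth and proper base change, and then compare with algebraic $K$-theory.

\begin{lemma}\label{spreading}
Let $V$ be a Frobenius module over a perfectoid frame $S$. Let $S_\infty$ be the $p$-completed colimit of a filtered system of perfectoid frames $S_\alpha$ over $S$. Then
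$$
\varinjlim_\alpha\,(V_{S_\alpha})^\Phi/p\,\simeq\,(V_{S_\infty})^\Phi/p .
$$
\end{lemma}

\begin{proof}
The cofiber of this map is killed by $p^2$, so we may check that it vanishes modulo $p$. We may thus replace $V$ by $V/p\oplus\Sigma V/p$. Let $\varpi=[p^\flat]$. Now $V$ is a perfect $\bN[1/\varpi]$-module with trivial class in $K_0$, so $V=W[1/\varpi]$ for a perfect $\bN$-module $W$. Rescaling $W\to V$ by $\varpi^n$ multiplies the Frobenius by $\varpi^{(p-1)n}$. We may therefore assume that $V^\Phi$ is obtained by inverting $\varpi$ on both sides of a map
$$
\varpi\psi-\can:W\to\can^*W
$$
and taking the fiber, where $\psi$ is $\varphi$-semilinear.

Since $W$ is perfect and $\bH$ is connective, $\can$ is an isomorphism on $\pi_j$ for $j\ll0$, uniformly over all frames above $S$. These homotopy groups are derived $\varpi$-complete, so a geometric series shows that $\varpi\psi-\can$ is bijective on them too. In low degrees, $V^\Phi$ is therefore the fiber of a map
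$$
W[1/\varpi]/W\to(\can^*W)[1/\varpi]/\can^*W .
$$
Modulo $p$, both terms commute with the colimit in question, because $A_{\mathrm{inf}}(S)/(p,\varpi)=S/p$ does. This proves the claim in low degrees. Bott periodicity gives it in all degrees.
\end{proof}

We allow $\Z_p$-local systems to have torsion.

\begin{theorem}\label{families}
Let $\mT$ be a smooth and proper category over a variety $Y$ over $K$. For each $i$ there is a $\Z_p$-local system $\mathbf L_i$ on $Y^{\mathrm{an}}$, whose stalk at each classical point $y$ is $\Et_i(\mT_{\overline y})$ with its Galois action.
\end{theorem}

\begin{proof}
The space $Y^{\mathrm{an}}$ is covered by the generic fibers of the completions of affine $\sO_K$-models of affine opens of $Y$. Apply de Jong's semistable alterations \cite[Theorem 6.5]{dJ} to these models. It follows that the v-site of $Y^{\mathrm{an}}$ has a basis of spaces $\mathrm{Spa}(S[1/p],S)$, where $S$ is a perfectoid frame and $\mT_S$ comes from a regular frame. On this basis $\Et(\mT_S)=V_S^\Phi$ for Frobenius modules $V_S$ which commute with base change, by Theorem \ref{perfectness}. Let $\mathcal F_n$ be the sheafification of $S\mapsto\pi_i(\Et(\mT_S)/p^n)$.

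Fix a geometric point of $\mathrm{Spa}(S[1/p],S)$, and let $S_\alpha$ run over the rings $\sO^+$ of its affinoid \'etale neighborhoods. Their completed colimit $S_\infty$ is a valuation ring with algebraically closed fraction field. By Lemma \ref{Lang}, $V_{S_\infty}\simeq P\otimes_{\KU}\bE$ for a perfect $\KU$-module $P$. Apply Lemma \ref{spreading} to the internal Homs between $V$ and $P\otimes_{\KU}\bE$. It shows that modulo $p^n$ this equivalence, its inverse, and the two homotopies are defined over some $S_\alpha$.

Over $S_\alpha$, the Artin-Schreier-Witt sequence shows that $\mathcal F_n$ is constant with finite value $\pi_i(P/p^n)$, and that it agrees with the presheaf on geometric points. So $\mathcal F_n$ is finite locally constant. It comes from the \'etale site by v-descent for finite \'etale maps \cite{Sch}. The stable images of the maps $\mathcal F_{n'}\to\mathcal F_n$ have stalks $\Et_i(\mT_{\overline y})/p^n$, and form the required local system.
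\end{proof}

\begin{remark}
If $Y$ is smooth and $K/\Q_p$ is finite, then $\mathbf L_i[1/p]$ is a de Rham local system. Indeed, by Liu-Zhu \cite{LZ} this can be checked at classical points, where it is Theorem \ref{comparison}.
\end{remark}

Write $F(\mT)=\LK K(\mT_C)$. The map $F\to\Et$ of Construction \ref{realization} is an equivalence on the unit, where both sides are $\LK K(\sO_C)=\KU$.

\begin{prop}\label{Ktheory}
Suppose that the class of the diagonal lies in the image of
$$
F(\mT)\otimes_{\KU}F(\mT^{\op})\to F(\mT\otimes\mT^{\op}).
$$
Then $F(\mT)\simeq\Et(\mT_C)$. This applies if $\mT_C$ is admissible in $\Perf(X)$ for a smooth projective variety $X$ over $C$. The map $F\to\Et$ is an equivalence for all $\mT$ if and only if $F$ satisfies the K\"unneth formula.
\end{prop}

\begin{proof}
A lift of the diagonal, together with the evaluation pairing, exhibits $F(\mT^{\op})$ as dual to $F(\mT)$. The triangle identities follow from those for $\mT$ by lax monoidality. Since $\Et$ is symmetric monoidal, the map $F\to\Et$ carries this duality datum to that of $\Et(\mT_C)$. A morphism of duality data is invertible. This proves the first claim, and the last claim follows from it.

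For smooth projective varieties, the K\"unneth formula follows from Thomason's descent theorem \cite{Tho} and the K\"unneth formula in \'etale cohomology. It passes to admissible subcategories, which are retracts.
\end{proof}

\begin{cor}\label{numerical}
For every smooth and proper $\mT$ over $K$, the quotient of $\pi_i\LK K(\mT_C)[1/p]$ by the kernel of its pairing with $\pi_{-i}\LK K(\mT_C^{\op})$ is a finite-dimensional de Rham representation of $G_K$.
\end{cor}

\begin{proof}
The pairing factors through $\Et$, so this quotient is a subquotient of $\Et_i(\mT_C)[1/p]$.
\end{proof}

\begin{cor}\label{integrality}
Let $\mT$ be a smooth and proper category over a field $k$ of characteristic zero. The characteristic polynomial of any $k$-linear endofunctor of $\mT$ on $\HP_i(\mT/k)$ has coefficients in $\Z$.
\end{cor}

\begin{proof}
By \cite{Toe}, we may assume that $k$ is finitely generated. Let $a$ be a coefficient. Any embedding $k\to\overline{\Q}_p$ lands in a finite extension of $\Q_p$. By Theorem \ref{comparison} it sends $a$ into $\Z_p$, since the endofunctor preserves the lattice $\Et_i$.

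If $a$ were transcendental, some embedding would send it outside $\Z_p$. If it were algebraic and irrational, the same would happen at a prime which does not split completely in $\Q(a)$. So $a$ is rational, and integral at every prime.
\end{proof}

\end{document}
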